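\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[body={17cm,22cm}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Af}{\mathbb A}
\newcommand{\Ad}{\mathbf A}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title{Arithmetic purity and polynomial parametrization for toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
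We prove that, over any number field, the integral points on the complement of a closed subset of codimension at least two in an affine space are parametrized by polynomials. By descent, the same holds for such complements in the smooth locus of any normal toric variety without non-constant units, and we determine how many polynomial families are needed. The same families parametrize the Brauer--Manin set. For complete toric varieties, this strengthens the arithmetic purity of strong approximation from a density statement to an exact description of all integral points.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $k$ be a number field. Deleting a closed subset of codimension $\ge2$ from a smooth $k$-variety changes neither its fundamental group nor its Brauer group, but it imposes a new condition on integral points at almost every place. The following question is due to Wittenberg \cite[Question 2.11]{Wit} and, with the Brauer--Manin obstruction, to Cao, Liang and Xu \cite{CLX}.

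\begin{question}\label{q1}
Is strong approximation preserved by the removal of a closed subset of codimension $\ge 2$?
\end{question}

Affine spaces were treated by Wei \cite{Wei} and by Cao and Xu \cite{CX}. Wei also settled the case of smooth toric varieties $X$ with $\bar k[X]^\times=\bar k^\times$, off a non-empty set of places. The main theorem of Chen \cite{Chen} omits no place. Let $X$ be a complete normal toric variety which is simplicial, or whose torus is split or anisotropic. Then $X_{sm}\setminus Z$ satisfies strong approximation with respect to $\Br_1(X_{sm})$ for every closed subset $Z$ of codimension $\ge2$. Wei, Xu and Zhu \cite{WXZ} extended this to all normal toric varieties with $\bar k[X]=\bar k$, and Wang \cite{Wang} to certain quotients of open subsets of representations. Huang \cite{Huang} proved a quantitative version for a class of split toric varieties over $\mathbb Q$.

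These results give the closure or the density of the set of integral points. One can ask for a description of the set itself, of a kind that explains why it is dense.

\begin{question}\label{q2}
Are there finitely many morphisms from affine spaces to $X_{sm}\setminus Z$ whose values at integral points are exactly the integral points, and whose values at integral adelic points are exactly the points of the integral Brauer--Manin set?
\end{question}

Already for $\Af^2\setminus\{0\}$ this is a form of Skolem's problem of parametrizing the solutions of $x_1y_1+x_2y_2=1$. That problem was solved over $\mathbb Z$ by Vaserstein \cite{Vas}, and over all rings of integers by Larsen and Nguyen \cite{LN}. Their proofs use the group law of $\mathrm{SL}_2$, which has no counterpart for a general $Z$. We are not aware of an earlier answer even for the set of $(x,y)\in\mathbb Z^2$ with $\gcd(x^3-2,y)=1$. In this paper we answer Question \ref{q2} affirmatively for every $Z$ of codimension $\ge 2$ and every normal toric variety with $\bar k[X]^\times=\bar k^\times$.

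\subsection{Notation and terminology}
Throughout, $S$ is a finite set of places of $k$ containing the archimedean ones. We write $\OO_S$ for the ring of $S$-integers, $\Ad_k$ for the adeles, $\Ad_k^S$ for the adeles without $S$-components, and
$$k_S=\prod_{v\in S}k_v,\qquad \widehat\OO^S=\prod_{v\notin S}\OO_v,\qquad \mathbf O_S=k_S\times\widehat\OO^S\subset\Ad_k .$$
Elements of a ring are \emph{coprime} if they generate the unit ideal. For a $k$-variety $V$, we denote by $V_{sm}$ its smooth locus and by $\Br_1(V)$ the kernel of $\Br(V)\to\Br(V_{\bar k})$. The torus of a toric variety need not be split.

A \emph{box} in $V(\Ad_k^S)$ is a non-empty compact open subset of the form $W=\prod_{v\notin S}W_v$. The basic example is $\prod_{v\notin S}\mathcal V(\OO_v)$ for a separated model $\mathcal V$ of finite type over $\OO_S$, when this product is non-empty. In that case $V(k)\cap W=\mathcal V(\OO_S)$.

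\begin{definition}
Let $F:V'\to V$ be a morphism of $k$-varieties.

(1) A subset of $V(k)$ is \emph{bounded} if it is relatively compact in $V(\Ad_k^S)$. For $V=\Af^N$, this means that it lies in $m^{-1}\OO_S^N$ for some integer $m\ge1$.

(2) The morphism $F$ \emph{lifts} a set $\Omega\subset V(k)$ if $\Omega\subset F(\Omega')$ for some bounded $\Omega'\subset V'(k)$.

(3) The morphism $F$ is \emph{integrally surjective} if it lifts every bounded set, for every $S$, and the same holds over every finite extension of $k$.
\end{definition}

\subsection{Main results}

\begin{theorem}\label{t1}
Let $X$ be a normal toric variety over $k$ with $\bar k[X]^\times=\bar k^\times$. Let $Z\subset X_{sm}$ be a closed subset of codimension $\ge2$, put $U=X_{sm}\setminus Z$, and let $W\subset U(\Ad_k^S)$ be a box. Then there are $k$-morphisms $F_1,\dots,F_h:\Af^N\to U$ with the following properties.
\begin{enumerate}
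\item The set $U(k)\cap W$ is the disjoint union of the sets $F_i(\OO_S^N)$.
\item The Brauer--Manin set $\bigl(U(k_S)\times W\bigr)^{\Br_1(X_{sm})}$ is the union of the sets $F_i(\mathbf O_S^N)$.
\item If $\bar k[X]=\bar k$, for instance if $X$ is complete, then $F_i(\OO_S^N)$ is dense in $F_i(\mathbf O_S^N)$ for every $i$.
\end{enumerate}
One can take for $h$ the number of universal torsors of $X_{sm}$ having an $\Ad_k^S$-point above $W$. No smaller number of morphisms satisfies \textup{(1)}.
\end{theorem}

\begin{theorem}\label{t2}
Let $f_1,\dots,f_m\in\OO_S[x_1,\dots,x_n]$ have greatest common divisor $1$ in $k[x_1,\dots,x_n]$. Then the set of solutions $(x,y)\in\OO_S^{n+m}$ of
$$f_1(x)y_1+\dots+f_m(x)y_m=1$$
is a finite union of sets $\Phi(\OO_S^N)$, where each $\Phi$ is a polynomial map with coefficients in $\OO_S$.
\end{theorem}

\begin{remark}
(1) As $W$ varies, assertions (2) and (3) of Theorem \ref{t1} give the density theorems of \cite{Chen} and \cite{WXZ}, which we do not use. The essential new point is assertion (1): \emph{every} integral point lies in one of the families. If $X$ is smooth, complete and split, then $h=1$.

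(2) The hypotheses of Theorem \ref{t1} cannot be dropped. If $W$ contains a rational point, assertion (2) forces some $F_i$ to be dominant, so that $U_{\bar k}$ has no non-constant units. This fails if $\bar k[X]^\times\neq\bar k^\times$, or if $Z$ is the union of two lines in $\mathbb P^2$.

(3) One family does not suffice in Theorem \ref{t2}. In a solution of $xy_1+3y_2=1$ by polynomials over $\mathbb Z$, the polynomial $x$ is constant modulo $3$.
\end{remark}

In Section 2 we construct an integrally surjective morphism from an affine space to any open subset of $\Af^n$ with complement of codimension $\ge2$. In place of a group law, we move a point along a curve by a multiple of the resultant that detects whether the curve meets the deleted set. Such a move depends polynomially on unconstrained parameters. The use of high powers of a unit, together with primes in arithmetic progressions, adapts ideas of Bass, Milnor and Serre \cite{BMS} and of Carter and Keller \cite{CK}, which also underlie \cite{Vas}. Both theorems are deduced in Section 3, the first by descent as in \cite{Wei} and \cite{Chen}.

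\section{Parametrization of open subsets of affine spaces}

Let $Z\subset\Af^n$ be a closed subset of codimension $\ge2$, with complement $U$ and closure $\overline Z\subset\mathbb P^n$. Choose forms $h_1,\dots,h_m$ in the Pl\"ucker coordinates which cut out the set of lines meeting $\overline Z$. If $Z=\emptyset$, take $m=1$ and $h_1=1$. Write $h_j(x,w)$ for the value of $h_j$ at $(1,x)\wedge(0,w)$. For $p=(w,t)\in\Af^n\times\Af^m$, put
$$\sigma_p(x)=x+\Bigl(\sum_j t_jh_j(x,w)\Bigr)w .$$
These are the shears used by Gromov and Winkelmann (see \cite{Win}), with the direction $w$ regarded as a parameter. If $\sigma_p(x)\ne x$, then the line through $x$ with direction $w$ misses $Z$. Hence $\sigma$ is a morphism $U\times\Af^{n+m}\to U$. Since $h_j(x+sw,w)=h_j(x,w)$, the inverse of $\sigma_{(w,t)}$ is $\sigma_{(w,-t)}$.

\begin{lemma}\label{move}
\textup{(1)} Let $K\supset k$ be a field and $x,x'\in U(K)$. Then $x'=\sigma_{p'}\sigma_p(x)$ for some $p,p'\in K^{n+m}$.

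\textup{(2)} Let $Z'\supset Z$ be closed of codimension $\ge2$ and put $U'=\Af^n\setminus Z'$. Let $\Omega\subset U(k)$ be bounded and let $W\subset U'(\Ad_k^S)$ be a box. Then there is a bounded set $\Lambda\subset k^{n+m}$ such that, for every $x\in\Omega$, one has $\sigma_{p'}\sigma_p(x)\in W$ for some $p,p'\in\Lambda$.
\end{lemma}

\begin{proof}
A general line through $x\in U(K)$ misses $\overline Z$. So the points $\sigma_p(x)$, for $p\in K^{n+m}$, include all $K$-points of a dense open subset of $\Af^n_K$. Applying this to $x$ and to $x'$ gives (1).

For (2), we first move each $x\in\Omega$ off $Z'$ by some $\sigma_p$ with $p\in\OO_S^{n+m}$. The resulting set is still bounded in $U(k)$. So we may assume that $\Omega\cap Z'=\emptyset$, and we must reach $W$ with one shear.

Let $\mathcal U,\mathcal U'$ be the complements in $\Af^n_{\OO_S}$ of the closures of $Z,Z'$. We claim that there are fractional ideals $I_v\subset k_v$ for $v\notin S$, almost all equal to $\OO_v$, such that
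\begin{equation}\label{local}
\text{for all $x\in\Omega$ and $v\notin S$, some $p_v\in I_v^{\oplus(n+m)}$ satisfies $\sigma_{p_v}(x)\in W_v$.}
\end{equation}
For any one place, such an $I_v$ exists by the first paragraph, because $W_v$ is open and $\Omega$ is relatively compact in $U(k_v)$. Next, take a non-zero $g\in\OO_S[x_1,\dots,x_n]$ vanishing on $Z'$. The coefficients of $g(\sigma_p(x))$, viewed as a polynomial in $p$, have no common zero on $U$. Hence, for almost all $v$ and all $x\in\mathcal U(\OO_v)$, this polynomial is integral and non-zero modulo $v$. Its degree is bounded, so it takes a unit value once the residue field is large. This proves the claim.

Fix $x\in\Omega$. Choose a finite set $\Sigma$ of places outside $S$ such that, for $v\notin S\cup\Sigma$, the $h_j$ are integral, $I_v=\OO_v$, and $x\in\mathcal U'(\OO_v)=W_v$. For $v\in\Sigma$, take $p_v=(w_v,t_v)$ as in \eqref{local}.

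Choose $w\in k^n$ close to $w_v$ for $v\in\Sigma$ and integral outside $S\cup\Sigma$. Such $w$ are Zariski dense and $x\notin Z'$, so we may also require the line $x+\Af^1w$ to miss $Z'$. Then $x+\OO_vw\subset W_v$ for all $v\notin S\cup\Sigma\cup\Sigma'$, where $\Sigma'$ is a finite set disjoint from $S\cup\Sigma$. Choose $t\in k^m$ close to $t_v$ for $v\in\Sigma$, close to $0$ for $v\in\Sigma'$, and integral at the remaining places outside $S$. Then $\sigma_{(w,t)}(x)\in W$, and $(w,t)$ lies in $\prod_vI_v^{\oplus(n+m)}$, which does not depend on $x$.
\end{proof}

Taking for $\Omega$ a single point, we recover the density of $U(k)$ in $U(\Ad_k^S)$ proved in \cite{Wei} and \cite{CX}.

\begin{definition}\label{moves}
Let $B$ be a commutative ring, $q\in B$, and $f\in B[z]$ a monic polynomial of degree $d\ge1$. Put $A=B[z]/(f)$, and let $\Nm$ denote the norms $A\to B$ and $A[t]\to B[t]$. A \emph{move} replaces a pair $(\xi,u)\in A\times B$ by one of the following.
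\begin{itemize}
\item[(I)] $(\xi+qu\zeta,\ u)$, where $\zeta\in A$.
\item[(II)] $(\xi,\ u+s\Nm\xi)$, where $s\in B$.
\item[(III)] $(\alpha(\tau),\ w(\tau))$, where $\alpha\in A[t]$ has degree $\le2$, $w\in B[t]$ has degree $\le2d$, and
$$(\alpha(0),w(0))=(\xi,u),\qquad \tau=qs\Res(\Nm\alpha,w),\qquad s\in B .$$
\end{itemize}
Resultants are taken with formal degrees $(2d,2d)$. The \emph{parameters} of a move are $\zeta$, $s$ and the non-constant coefficients of $\alpha$ and $w$, where elements of $A$ are written in the basis $1,z,\dots,z^{d-1}$.
\end{definition}

Moves commute with base change, and a move whose parameters vanish is the identity. The resultant is invariant under translation of $t$. So a move of type (III) leads from $(\alpha(t_0),w(t_0))$ to $(\alpha(t_1),w(t_1))$ whenever $q\Res(\Nm\alpha,w)$ divides $t_1-t_0$.

\begin{lemma}\label{preserve}
A move does not change $\xi$ modulo $q$. If $\Nm\xi$ and $u$ are coprime, they remain so after a move.
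\end{lemma}

\begin{proof}
Only the second assertion for type (III) needs an argument. Let $\mathfrak p$ be a maximal ideal of $B$. If $\tau\in\mathfrak p$, the pair is unchanged modulo $\mathfrak p$. Otherwise the resultant is not in $\mathfrak p$, so $\Nm\alpha$ and $w$ have no common root in $B/\mathfrak p$.
\end{proof}

In the next three statements we write $R=\OO_S$ and fix $d\ge1$. Put
$$D=d\,[k:\mathbb Q],\qquad e=\lcm(1,2,\dots,16D).$$
We fix distinct prime numbers $\lambda_1,\dots,\lambda_d$ which do not divide $e$, are unramified in $k$, and lie below no place of $S$. We let $f\in R[z]$ be \emph{any} monic polynomial of degree $d$ with discriminant $\delta\neq0$, and put $A=R[z]/(f)$.

\begin{lemma}\label{primes}
Let $\mu\in R\setminus\{0\}$, and let $c\in A$ be invertible modulo $\mu$.

\textup{(1)} For every integer $M\ge1$ there is $\gamma\in c+\mu A$ with $\Nm\gamma\ne0$ such that the exponent $M'$ of $(R/\Nm\gamma)^\times$ satisfies $\gcd(M,M')\mid e$.

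\textup{(2)} Assume that $\mu\delta$ is coprime to $\lambda_1\cdots\lambda_d$. Then there are $\gamma_1,\gamma_2\in c+\mu A$, with norms coprime to $\lambda_1\cdots\lambda_d$, such that the $\lambda_j$ generate $(R/\Nm\gamma_1)^\times$ modulo $e$-th powers and are all $e$-th powers in $(R/\Nm\gamma_2)^\times$.
\end{lemma}

\begin{proof}
Write $A\otimes_Rk=L_1\times\dots\times L_r$ as a product of fields, where $r\le d$, and put $D_i=[L_i:\mathbb Q]$. The integral closure $\widetilde A=\prod_i\widetilde A_i$ of $R$ in this algebra satisfies $\delta\widetilde A\subset A$. After changing $c$ modulo $\mu$, we may assume that it is invertible modulo $\mu\delta$. Put $\mathfrak m_i=\mu\delta\widetilde A_i\cap\OO_{L_i}$, and let $c_i\in\OO_{L_i}\setminus\{0\}$ represent the image of $c$ in $\widetilde A_i/\mu\delta=\OO_{L_i}/\mathfrak m_i$.

Any $\gamma\in\prod_i\OO_{L_i}$ whose components are congruent to the $c_i$ modulo the $\mathfrak m_i$ lies in $c+\mu A$. We shall take these components to be products of generators of prime ideals of absolute degree one. Their residue characteristics $p$ will be distinct and different from the $\lambda_j$, and will lie below no place of $S$. Then $R/\Nm\gamma=\prod_p\mathbb F_p$.

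(1) Let $m$ be a positive integer divisible by $eM$ and by all the $\mathfrak m_i$. We may take the $c_i$ coprime to $m$. For a prime $\ell\mid M$, let $\ell^j$ be the least power of $\ell$ not dividing $e$. It divides $m$ and exceeds $16D$, so $(\mathbb Z/\ell^j)^\times$ has more than $8D$ elements. An element of this group has at most $2D_i$ preimages under the $D_i$-th power map, and $\sum_iD_i=D$. Hence there is an integer $a$ coprime to $m$ such that
$$a^{D_i}\not\equiv\pm1,\ \pm N_{L_i/\mathbb Q}(c_i)\pmod{\ell^j}\qquad\text{for all $i$ and all $\ell\mid M$.}$$
By Dirichlet's theorem for ray classes, there are generators $\pi_i,\pi_i'$ of prime ideals as above with $\pi_i\equiv a$ and $a\pi_i'\equiv c_i$ modulo $m$. Their residue characteristics are their absolute norms up to sign, so none of them is $1$ modulo $\ell^j$. Thus $\gamma=(\pi_i\pi_i')_i$ works.

(2) Let $H$ be the ray class field of $L_i$ modulo $\mathfrak m_i$, and let $\zeta_e$ be a primitive $e$-th root of unity. The field $H(\zeta_e)$ is unramified over $\mathbb Q$ at every $\lambda_j$. Therefore
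$$E=H\bigl(\zeta_e,\lambda_1^{1/e},\dots,\lambda_d^{1/e}\bigr)$$
has Galois group $\langle\zeta_e\rangle^d$ over $H(\zeta_e)$. It is also Galois over $L_i$. So there is $\phi\in\Gal(E/L_i)$ which restricts on $H$ to the Artin symbol of $(c_i)$, multiplies $\lambda_i^{1/e}$ by $\zeta_e$, and fixes the other $\lambda_j^{1/e}$.

By Chebotarev's theorem, $\phi$ is a Frobenius element for infinitely many primes of $L_i$ of absolute degree one. Each has a generator congruent to $c_i$ modulo $\mathfrak m_i$. Under the Kummer isomorphism
$$\mathbb F_p^\times/\mathbb F_p^{\times e}\cong\langle\zeta_e\rangle/\langle\zeta_e^{p-1}\rangle,$$
the class of $\lambda_i$ is a generator and the other $\lambda_j$ are trivial. Doing this for every $i$ gives $\gamma_1$. To get $\gamma_2$, let $\phi$ fix all the $\lambda_j^{1/e}$ instead.
\end{proof}

Moves are now taken over $B=k$, and we keep track of the denominators of their parameters.

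\begin{lemma}\label{power}
Let $q,\lambda\in R\setminus\{0\}$, $a\in R$ and $\xi\in A$. Assume that $\nu=\Nm\xi$ is non-zero and coprime to $qa$. Then $(\xi,\lambda a^e)$ is obtained from $(\xi,\lambda)$ by five moves with parameters in $\lambda^{-2d}R$.
\end{lemma}

\begin{proof}
Multiplying all second coordinates by $\lambda$ turns a sequence of moves into another one. In type (I) the parameter $\zeta$ becomes $\zeta/\lambda$, in type (II) $s$ becomes $\lambda s$, and in type (III) $(w,s)$ becomes $(\lambda w,\lambda^{-2d}s)$. So we may assume that $\lambda=1$. At the cost of a final move of type (II), we may change $a$ modulo $\nu$. We therefore assume that $a\ne0$ and $a\equiv1\pmod q$.

Put $\tau=q\nu^{2d}$, which is coprime to $a$, and let $M$ be the order of $(R/\nu)^\times$. By Lemma \ref{primes}(1) there is $\gamma\in A$, of norm $\nu'\neq 0$, such that
$$\gamma\equiv1\pmod\tau,\qquad \xi\gamma\equiv1\pmod a,\qquad \gcd(M,M')\mid e,$$
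where $M'$ is the exponent of $(R/\nu')^\times$. Note that $\nu'\equiv1\pmod\nu$ and that $\nu'$ is coprime to $a$. Choose an integer $m\geq 1$ with $m\equiv e\pmod M$ and $m\equiv0\pmod{M'}$. Comparing both sides modulo $\nu$ and modulo $\nu'$, we get
\begin{equation}\label{cong}
a^m\equiv1+(a^e-1)\nu'\pmod{\nu\nu'} .
\end{equation}
By the congruences on $\gamma$, there are polynomials
$$\alpha(t)=t^2+\alpha_1t+1,\qquad \beta(t)=t^2+\beta_1t+1$$
in $A[t]$ with $\alpha(a)=\xi\gamma$ and $\beta(\tau)=\gamma$. Their norms are monic of degree $2d$ with constant term $1$.

Let $w\in R[t]$ be the remainder of $t^m$ on division by $(t-1)\Nm\alpha(t)$. Then $\deg w\le2d$, whatever the size of $m$, and
$$w(1)=1,\qquad w(a)\equiv a^m\pmod{\nu\nu'},\qquad \Res(\Nm\alpha,w)=1 .$$
The last equality holds because the roots of $\Nm\alpha$ have product $1$. Put $w'(t)=1+(a^e-1)\Nm\beta(t)$, so that $\Res(\Nm(\xi\beta),w')=\nu^{2d}$. Now consider
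$$(\xi,1)\xrightarrow{\rm(I)}(\alpha(1),1)\xrightarrow{\rm(III)}(\xi\gamma,w(a))\xrightarrow{\rm(II)}(\xi\gamma,w'(\tau))\xrightarrow{\rm(III)}(\xi,a^e).$$
Each of these moves has parameters in $R$. For the first, this is because $\alpha(1)\equiv\alpha(a)\equiv\xi\pmod q$. The second follows $(\alpha,w)$ from $t=1$ to $t=a$, and $q$ divides $a-1$. The third is given by \eqref{cong}. The fourth follows $(\xi\beta,w')$ from $t=\tau=q\nu^{2d}$ to $t=0$.
\end{proof}

\begin{proposition}\label{fifteen}
Let $q,u\in R$ and $\xi\in A$. Assume that $\Nm\xi$ is coprime to $qu$, and that $qu\delta$ is coprime to $\lambda_1\cdots\lambda_d$. Then $(\xi,u)$ is obtained from $(\xi,1)$ by fifteen moves with parameters in $(\lambda_1\cdots\lambda_d)^{-2de}R$.
\end{proposition}

\begin{proof}
The $\lambda_j$ are not units of $R$, so elements coprime to them are non-zero. Apply Lemma \ref{primes}(2) with $\mu=qu$ and $c=\xi$. The norms of $\gamma_1$ and $\gamma_2$ are non-zero and coprime to $qu$. There are $\lambda=\prod_j\lambda_j^{e_j}$ with $0\le e_j<e$, and $a_i\in R$ coprime to $\Nm\gamma_i$, such that
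$$u\equiv\lambda a_1^e\pmod{\Nm\gamma_1},\qquad \lambda\equiv a_2^e\pmod{\Nm\gamma_2}.$$
Writing $\Rightarrow$ for the five moves of Lemma \ref{power}, we have
\begin{align*}
(\xi,1)&\xrightarrow{\rm(I)}(\gamma_2,1)\Rightarrow(\gamma_2,a_2^e)\xrightarrow{\rm(II)}(\gamma_2,\lambda)\\
&\xrightarrow{\rm(I)}(\gamma_1,\lambda)\Rightarrow(\gamma_1,\lambda a_1^e)\xrightarrow{\rm(II)}(\gamma_1,u)\xrightarrow{\rm(I)}(\xi,u).
\end{align*}
Since $\gamma_1\equiv\gamma_2\equiv\xi\pmod{qu}$, all the parameters lie in $\lambda^{-2d}R$.
\end{proof}

\begin{proposition}\label{affine}
Let $Z\subset\Af^n_k$ be a closed subset of codimension $\ge2$ and put $U=\Af^n\setminus Z$. Then there is an integrally surjective morphism $F:\Af^N\to U$ such that $F(K^N)=U(K)$ for every field $K\supset k$.
\end{proposition}

\begin{proof}
We argue by induction on $n$. There is nothing to prove if $Z=\emptyset$, and this covers $n\le1$. Assume that $Z\neq\emptyset$.

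\emph{Step 1. Choice of coordinates.} Let $Z_1\supset Z$ be a reduced closed subscheme of pure codimension $2$. By Noether normalization and the primitive element theorem, there are linear coordinates $(b,x,y)\in\Af^{n-2}\times\Af^1\times\Af^1$ such that $k[Z_1]$ is finite and torsion-free over $k[b]$, and $x$ generates the \'etale algebra $k[Z_1]\otimes_{k[b]}k(b)$. Let $f(b,z)\in k[b][z]$ be the characteristic polynomial of $x$. It is monic and separable, say of degree $d$. There are $\Delta\in k[b]\setminus\{0\}$ and $r\in k[b,x]$ such that
$$u:=\Delta(b)y-r(b,x)$$
vanishes on $Z_1$. We now translate $b$, rescale $(\Delta,r)$, replace $x$ by an integer multiple, and translate $y$. In this way we may assume that $f(0,z)$ is separable with coefficients in $\OO_k$, and that $\Delta(0)=u(0)=1$. Put
$$U'=\Af^n\setminus\{f(b,x)=\Delta u=0\}\subset U,\qquad U''=\Af^{n-1}\setminus\{f(b,x)=\Delta=0\}.$$
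Both deleted sets have codimension $\ge2$. By induction there are a polynomial ring $B_0$ over $k$ and an integrally surjective morphism $(\mathbf b,\mathbf x_0):\operatorname{Spec}B_0\to U''$.

\emph{Step 2. A morphism to $U'$.} Put $\mathbf f(z)=f(\mathbf b,z)$ and $q=\Delta(\mathbf b)$. Starting from the pair $(\mathbf x_0-z,1)$, apply the moves (I), (II), (III) in turn, fifteen times over, with independent indeterminates as parameters. Let $B$ be the polynomial ring over $B_0$ in these indeterminates. Every sequence of fifteen moves is a specialization of this one. By Lemma \ref{preserve}, the resulting pair has the form
$$(\xi,P)=\bigl(\mathbf x_0-z+q\,g(z),\ P\bigr),\qquad g\in B[z],\quad\deg g<d,$$
and $P$ is coprime to $Q:=\Nm\xi$.

We have to return from $\xi$ to an element of the form $\mathbf x-z$. The element $E=Q^d\,\mathbf f(P/Q)\in B$ is congruent to $P^d$ modulo $Q$. So there is $Q'\in B$ with $QQ'\equiv1\pmod E$. Define
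$$\mathbf x=\mathbf x_0+q\,g(PQ'),\qquad \mathbf u=P-\mathbf xQ+\mathbf x\,\mathbf f(\mathbf x).$$
We claim that $\mathbf f(\mathbf x)$ and $\mathbf u$ are coprime. Suppose that both vanish at a geometric point of $\operatorname{Spec}B$. At this point $P=\mathbf xQ$, hence $Q\ne0$ and $E=Q^d\mathbf f(\mathbf x)=0$. It follows that $PQ'=\mathbf x$, and so $\mathbf x_0-\mathbf x+q\,g(\mathbf x)=0$. Thus $\xi$ vanishes at the root $\mathbf x$ of $\mathbf f$. This gives $Q=0$, a contradiction.

Next, $\mathbf f(\mathbf x)\equiv\mathbf f(\mathbf x_0)\pmod q$, and $(\mathbf b,\mathbf x_0)$ maps to $U''$. So there are $q_1,q_2\in B$ with $q_1q+q_2\mathbf f(\mathbf x)=1$. With one more indeterminate $s$, put
$$\mathbf y=q_1\bigl(\mathbf u+r(\mathbf b,\mathbf x)\bigr)+q_2\,\mathbf f(\mathbf x)\,s .$$
Then $q\mathbf y-r(\mathbf b,\mathbf x)\equiv\mathbf u\pmod{\mathbf f(\mathbf x)}$. Therefore
$$F'=(\mathbf b,\mathbf x,\mathbf y):\operatorname{Spec}B[s]\longrightarrow U'$$
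is a morphism from an affine space to $U'$.

\emph{Step 3. The morphism $F'$ lifts the rational points of some box.} Choose $\lambda_1,\dots,\lambda_d$ as before Lemma \ref{primes}, and coprime to the discriminant of $f(0,z)$. Let $\Sigma$ consist of the places $v\notin S$ which divide some $\lambda_j$ or at which some coefficient of $f$, $\Delta$ or $r$ is not integral. We define a box $W\subset U'(\Ad_k^S)$ as follows.
\begin{itemize}
\item For $v\notin S\cup\Sigma$, let $W_v$ be the set of points of $\OO_v^n$ at which $f(b,x)$ and $\Delta u$ are coprime.
\item For $v\in\Sigma$, let $W_v\subset\OO_v^n$ be a compact open neighbourhood of $0$ on which $f(b,z)\in\OO_v[z]$ and $\Delta,u$ are units. If $v$ divides some $\lambda_j$, we also require the discriminant of $f(b,z)$ to be a unit on $W_v$.
\end{itemize}

Let $(b,x,y)\in U'(k)\cap W$. The points $(b,x)$ form a bounded subset of $U''(k)$. So we can specialize the variables of $B_0$, within a fixed bounded set, in such a way that $(\mathbf b,\mathbf x_0)=(b,x)$. Since $\Nm(x-z)=f(b,x)$, Proposition \ref{fifteen} applies to the polynomial $f(b,z)$, to $q=\Delta(b)$ and to the pair $(x-z,u)$. Hence we can specialize the other variables of $B$, again within a fixed bounded set, so that $(\xi,P)=(x-z,u)$.

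As $q\ne0$, the polynomial $g$ specializes to $0$. It follows that $\mathbf x=x$, $Q=f(b,x)$ and $\mathbf u=u$. Finally, $s=y$ gives $\mathbf y=q_1qy+q_2f(b,x)y=y$. Thus $F'$ lifts $U'(k)\cap W$.

\emph{Step 4. Conclusion.} Define $F(\,\cdot\,,p,p')=\sigma_p\circ\sigma_{p'}\circ F'$, with the shears attached to $Z$. By Lemma \ref{move}(1), $F$ is surjective on $K$-points. By Lemma \ref{move}(2), Step 3 and the formula for the inverse of a shear, $F$ lifts every bounded subset of $U(k)$. The construction of $F$ involves neither $S$, nor $e$, nor the $\lambda_j$. So Step 3 and Lemma \ref{move} apply to the same $F$ over every finite extension of $k$ and for every $S$.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{t1}}
We need two lemmas. The first collects standard facts from descent theory. The second merges congruence classes by means of integer-valued polynomials, in the spirit of Frisch \cite{Fr}.

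\begin{lemma}\label{torsor}
Let $U$ be a smooth $k$-variety and $W\subset U(\Ad_k^S)$ a box. Let $\pi:Y\to U$ be a torsor under a linear algebraic group $G$, with twists $\pi_c:Y_c\to U$ for $c\in H^1(k,G)$. Put $W_c=W\cap\pi_c(Y_c(\Ad_k^S))$. Then each $W_c$ is compact, only finitely many are non-empty, and $\pi_c$ lifts $W\cap\pi_c(Y_c(k))$.
\end{lemma}

\begin{proof}
Spread $\pi$ out to a torsor $\mathcal Y\to\mathcal U$ under a smooth model $\mathcal G$ of $G$. If $W_c\ne\emptyset$, then $c$ comes from $H^1(\OO_v,\mathcal G)$ at all places $v$ outside a fixed finite set. There are only finitely many such classes \cite[Theorem 6.5.13]{Po}.

For the other assertions we may replace $\pi$ by $\pi_c$, and so assume that $c$ is trivial. The map $Y(k_v)\to U(k_v)$ is open. Its image is also closed, since the images of the local twists partition $U(k_v)$. For almost all $v$ we have
$$\mathcal U(\OO_v)\cap\pi(Y(k_v))=\pi(\mathcal Y(\OO_v)).$$
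Indeed, a point of the left-hand side lifts integrally to the finite \'etale cover $\mathcal Y/\mathcal G^0$, and then to $\mathcal Y$ by Lang's theorem and Hensel's lemma. Hence $W_c=\pi(C)$ for a compact set $C\subset Y(\Ad_k^S)$.

By the finiteness of class numbers \cite[Theorem 5.1]{PR}, we have $G(\Ad_k^S)=G(k)C'$ with $C'$ compact. A point $y\in Y(k)$ with $\pi(y)\in W$ lies in $G(\Ad_k^S)\,C$. So its $G(k)$-orbit meets the compact set $C'C$.
\end{proof}

\begin{lemma}\label{exact}
Let $F:\Af^N\to U$ be a morphism, and let $W\subset U(\Ad_k^S)$ be a box meeting $F(\OO_S^N)$. Then there is a morphism $\psi:\Af^{N+1}\to\Af^N$, surjective on $K$-points for every field $K\supset k$, such that
$$F\bigl(\psi(\OO_S^{N+1})\bigr)=F(\OO_S^N)\cap W .$$
\end{lemma}

\begin{proof}
For $v\notin S$, the set $C_v=\OO_v^N\cap F^{-1}(W_v)$ is non-empty, compact and open, and it equals $\OO_v^N$ for almost all $v$. Choose an integer $m\ge1$ such that every $C_v$ is a union of cosets of $m\OO_v^N$.

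For each $v\notin S$ dividing $m$, take a locally constant map $\OO_v\to C_v$ whose image meets all these cosets. Polynomials are dense among the continuous functions $\OO_v\to k_v$, so this map agrees modulo $m\OO_v^N$ with a polynomial map. Approximating the coefficients, we find $\phi\in k[s]^N$ which has this property at all these places and has integral coefficients at the other places outside $S$. Put $\psi(s,t)=\phi(s)+mt$. By the Chinese remainder theorem, $\psi(\OO_S^{N+1})=k^N\cap\prod_vC_v$.
\end{proof}

We now prove Theorem \ref{t1}. Since $X$ is normal, we may replace it by $X_{sm}$. Let $T$ be its torus, and let $M$ be the quasi-trivial torus whose character group is the group of $T_{\bar k}$-invariant divisors of $X_{\bar k}$. As $\bar k[X]^\times=\bar k^\times$, we have an exact sequence
$$1\to G\to M\to T\to1,$$
where $G$ is the group of multiplicative type dual to $\Pic(X_{\bar k})$.

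Cox's construction \cite{Cox} is Galois equivariant (see also \cite{Wang}). It extends $M\to T$ to an $M$-equivariant universal torsor $\pi:\mathcal T\to X$. Here $\mathcal T$ is an open subset, with complement of codimension $\ge2$, of the affine space $\prod_j R_{K_j/k}\Af^1\cong\Af^n$ containing $M=\prod_jR_{K_j/k}\mathbb G_m$. For $t\in T(k)$, the composite of $\pi$ with translation by $t$ is the twist of $\pi$ by the image of $t^{\pm1}$ in $H^1(k,G)$. Since $H^1(k,M)=0$, every universal torsor arises in this way.

Thus, for each $c\in H^1(k,G)$, the restriction $\pi_c:Y_c\to U$ of the corresponding universal torsor has total space $Y_c=\Af^n\setminus Z_c$, with $Z_c$ of codimension $\ge2$. By descent theory \cite[Theorem 6.1.2]{Sko},
\begin{equation}\label{descent}
U(k)=\bigsqcup_c\pi_c(Y_c(k)),\qquad U(\Ad_k)^{\Br_1(X)}=\bigcup_c\pi_c(Y_c(\Ad_k)).
\end{equation}
Let $\Xi$ be the set of $c$ with $W_c\ne\emptyset$. It is finite by Lemma \ref{torsor}, and we put $h=\#\Xi$.

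\emph{Proof of \textup{(1)}.} Let $c\in\Xi$ and $\Omega_c=W\cap\pi_c(Y_c(k))$. By Lemma \ref{move}, $Y_c(k)$ is dense in $Y_c(\Ad_k^S)$. So $\Omega_c$ is dense in $W_c$, and in particular it is non-empty.

By Lemma \ref{torsor}, $\Omega_c$ is the image of a bounded subset of $Y_c(k)$. Compose $\pi_c$ with the morphism given by Proposition \ref{affine} for $Y_c$, and rescale the variables. We obtain a morphism $F:\Af^{N'}\to U$, factoring through $\pi_c$, with $F(\OO_S^{N'})\cap W=\Omega_c$. Lemma \ref{exact} now gives $F_c:\Af^N\to U$ such that
\begin{equation}\label{Fc}
F_c(\OO_S^N)=\Omega_c,\qquad F_c(K^N)=\pi_c(Y_c(K))\quad\text{for every field $K\supset k$.}
\end{equation}
By adding dummy variables, we may take the same $N$ for all $c\in\Xi$. Assertion (1) follows from \eqref{descent}.

\emph{Minimality of $h$.} We have $H^1(\Af^N_k,G)=H^1(k,G)$ by \cite[Corollary 2.3.9]{Sko}. So any morphism $\Af^N\to U$ maps $k^N$ into a single set $\pi_c(Y_c(k))$. Since the $h$ sets $\Omega_c$ are non-empty, at least $h$ morphisms are needed.

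\emph{Proof of \textup{(2)}.} The compact sets $F_c((\widehat\OO^S)^N)$ and $W_c$ both contain $\Omega_c$ as a dense subset, so they are equal. Together with \eqref{Fc} for $K=k_v$, $v\in S$, this gives
\begin{equation}\label{adelic}
F_c(\mathbf O_S^N)=\pi_c(Y_c(\Ad_k))\cap\bigl(U(k_S)\times W\bigr).
\end{equation}
Assertion (2) follows from \eqref{descent}.

\emph{Proof of \textup{(3)}.} Assume that $\bar k[X]=\bar k$. Then the primitive generators $u_\rho$ of the rays of the fan generate the whole space as a cone. So there is a relation $\sum_\rho a_\rho u_\rho=0$ with positive integers $a_\rho$, which we make Galois invariant by summing its conjugates. Such relations are also the key to \cite{Chen}, \cite{WXZ} and \cite{Wang}. We obtain a cocharacter $\chi:\mathbb G_m\to G$ acting linearly on $\Af^n$ with positive weights.

Let $y\in Y_c(k)$. The points $\chi(\tau)^{-1}(z-y)$, for $z\in Z_c$ and $\tau\in\mathbb G_m$, form a set of dimension $\le n-1$. For $y'\in Y_c(k)$ outside its closure, the formula
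$$\varphi(\tau)=y+\chi(\tau)y'$$
defines a morphism $\Af^1\to Y_c$ with $\varphi(0)=y$. Take $\tau_0\in\OO_S$ with $|\tau_0|_v>1$ for all $v\in S$. If the integers $m_j$ grow fast enough, then $\tau_j=j!\,\tau_0^{m_j}$ tends to $0$ in $\Ad_k^S$ and to infinity at every $v\in S$. Hence $\pi_c(\varphi(\tau_j))\to\pi_c(y)$ in $U(\Ad_k^S)$, while
$$\pi_c(\varphi(\tau_j))=\pi_c\bigl(y'+\chi(\tau_j)^{-1}y\bigr)\longrightarrow\pi_c(y')\quad\text{in }U(k_S).$$
The points $y$ are dense in $Y_c(\Ad_k^S)$ and, for each $y$, the admissible $y'$ are dense in $Y_c(k_S)$. So $\pi_c(Y_c(k))$ is dense in $\pi_c(Y_c(\Ad_k))$. Intersecting with the open set $U(k_S)\times W$, and using \eqref{Fc} and \eqref{adelic}, we obtain (3). \qed

\begin{corollary}
Let $V$ be a representation of a linear algebraic $k$-group $G$, and let $Y\subset V$ be a $G$-stable open subset with complement of codimension $\ge2$. Suppose that $Y\to X$ is a $G$-torsor over a $k$-variety $X$; for example, $X$ may be a Grassmannian. Then assertion \textup{(1)} of Theorem \ref{t1} holds, with finitely many morphisms, for every open subset $U\subset X$ with complement of codimension $\ge2$.
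\end{corollary}

\begin{proof}
By Hilbert's Theorem 90, every twist of the torsor over $U$ is an open subset of an affine space with complement of codimension $\ge2$. The proof of (1) uses nothing else.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
The common zero locus $Z$ of the $f_i$ has codimension $\ge2$. The points $x\in\OO_S^n$ at which $f_1,\dots,f_m$ are coprime form a bounded subset of $(\Af^n\setminus Z)(k)$. By Proposition \ref{affine} and a rescaling, they all lie in $F(\OO_S^{N'})$ for some morphism $F:\Af^{N'}\to\Af^n\setminus Z$.

By the Nullstellensatz, there is a vector $g=(g_1,\dots,g_m)$ of polynomials over $k$ with $\sum_if_i(F(t))g_i(t)=1$. The polynomial map
$$\Psi(t,z)=\Bigl(F(t),\ z+\bigl(1-\textstyle\sum_if_i(F(t))z_i\bigr)g(t)\Bigr),\qquad (t,z)\in\Af^{N'}\times\Af^m=\Af^N,$$
satisfies the equation identically. Every solution $(x,y)\in\OO_S^{n+m}$ equals $\Psi(t,y)$ for some $t\in\OO_S^{N'}$.

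Choose an integer $l\ge1$ such that $l\Psi$ has coefficients in $\OO_S$. For $p\in\OO_S^N$, the non-constant coefficients of $\Phi_p(s)=\Psi(p+ls)$ lie in $\OO_S$. So either $\Phi_p$ has coefficients in $\OO_S$, or none of its values on $\OO_S^N$ is integral. Let $p$ run through representatives of the finite set $(\OO_S/l)^N$. The maps $\Phi_p$ of the first kind are the required families. \qed

\begin{thebibliography}{99}

\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\mathrm{SL}_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem{CLX} Y. Cao, Y. Liang and F. Xu, \emph{Arithmetic purity of strong approximation for homogeneous spaces}, J. Math. Pures Appl. 132 (2019), 334--368.

\bibitem{CX} Y. Cao and F. Xu, \emph{Strong approximation with Brauer--Manin obstruction for toric varieties}, Ann. Inst. Fourier 68 (2018), 1879--1908.

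\bibitem{CK} D. Carter and G. Keller, \emph{Bounded elementary generation of $\mathrm{SL}_n(\mathcal O)$}, Amer. J. Math. 105 (1983), 673--687.

\bibitem{Chen} S. Chen, \emph{Arithmetic purity of strong approximation for complete toric varieties}, Math. Z. 306 (2024), article 23; arXiv:2207.09100.

\bibitem{Cox} D. A. Cox, \emph{The homogeneous coordinate ring of a toric variety}, J. Algebraic Geom. 4 (1995), 17--50.

\bibitem{Fr} S. Frisch, \emph{Remarks on polynomial parametrization of sets of integer points}, Comm. Algebra 36 (2008), 1110--1114.

\bibitem{Huang} Z. Huang, \emph{Equidistribution of rational points and the geometric sieve for toric varieties}, arXiv:2111.01509.

\bibitem{LN} M. Larsen and D. Q. N. Nguyen, \emph{Polynomial parametrization for $\mathrm{SL}_2$ over quadratic number rings}, Int. Math. Res. Not. (2021).

\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

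\bibitem{Po} B. Poonen, \emph{Rational points on varieties}, Grad. Stud. Math. 186, Amer. Math. Soc., 2017.

\bibitem{Sko} A. Skorobogatov, \emph{Torsors and rational points}, Cambridge Tracts in Math. 144, Cambridge Univ. Press, 2001.

\bibitem{Vas} L. Vaserstein, \emph{Polynomial parametrization for the solutions of Diophantine equations and arithmetic groups}, Ann. of Math. 171 (2010), 979--1009.

\bibitem{Wang} Y. Wang, \emph{The linear positive torsor presentation and arithmetic purity of strong approximation}, arXiv:2610.21762.

\bibitem{Wei} D. Wei, \emph{Strong approximation for a toric variety}, Acta Math. Sin. (Engl. Ser.) 37 (2021), 95--103.

\bibitem{WXZ} D. Wei, F. Xu and Y. Zhu, \emph{Arithmetic purity of strong approximation for toric varieties with constant global sections}, arXiv:2608.28204.

\bibitem{Win} J. Winkelmann, \emph{On automorphisms of complements of analytic subsets in $\mathbb C^n$}, Math. Z. 204 (1990), 117--127.

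\bibitem{Wit} O. Wittenberg, \emph{Rational points and zero-cycles on rationally connected varieties over number fields}, arXiv:1604.08543.

\end{thebibliography}

\end{document}
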